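# Tame convex problems can be solved superlinearly with a first-order black box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that minimizes any convex semialgebraic or subanalytic function over a ball to accuracy $\varepsilon$ with $O((\log\log 1/\varepsilon)^2)$ oracle calls. Each call returns a value and one arbitrary subgradient, and every call is counted. No smoothness, sharpness, uniqueness, strict complementarity or knowledge of the optimal value is assumed. A second algorithm is superlinear at every nondegenerate partly smooth minimizer with quadratic growth. At such minimizers of subanalytic functions it attains the optimal order $\log\log 1/\varepsilon$.

## 1. Introduction

A *first-order oracle* for a convex function returns its value and one subgradient at a query point. A method is *superlinear* (in the R-sense) if it reaches accuracy $\varepsilon$ in $o(\log 1/\varepsilon)$ calls.

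Over all Lipschitz convex functions on a ball in $\mathbb R^n$, the complexity is $\Theta(n\log 1/\varepsilon)$ for small $\varepsilon$ [NY]. Can a black-box method be superlinear on the nonsmooth functions that arise in practice? This question goes back to Lemaréchal in the 1970s. See [MS12] for its history and [L20, Question 3] for a recent formulation.

### Previous results

The strongest results I know are the following.

- Lemaréchal and Mifflin [LM] gave a superlinear method in one variable, under regularity assumptions.
- The $\mathcal{VU}$-algorithm [MS05] is superlinear in its *serious steps*, given nondegeneracy and suitable second-order approximations. This does not bound the total number of calls; see [DJ].
- Lewis and Wylie [LW] and Gebken and Ulbrich [GU1, GU2] count all calls for certain *finite maxima* of smooth functions. Under quadratic growth they need *Hessians*. For infinite maxima, such as the largest eigenvalue, [GU1] bounds only serious steps.
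- SuperPolyak [CD] is first-order and superlinear, but needs *sharp growth* and the *optimal value*. Removing the latter is posed there as an open problem.
- For structured nonsmooth functions with quadratic growth, first-order methods achieve nearly linear [DJ] or linear [LZ] rates. Unlike ours, these rates are dimension-free.

Outside the black-box model, Renegar [R] obtains $\log\log 1/\varepsilon$ dependence for explicitly given semialgebraic problems.

### New results

Let $B$ be the closed Euclidean unit ball, and let $0<\varepsilon\le 1/20$. An *instance* consists of:

- a convex function $\varphi:\mathbb R^m\to\mathbb R$, $m\ge2$, given by a first-order oracle;
- a known $R$ such that $K=\{\varphi\le0\}$ satisfies $B\subset K\subset RB$;
- a known nonzero linear function $h$.

A point $z\in K$ is *$\varepsilon$-optimal* if $h(z)-\min_Kh\le\varepsilon(\max_Kh-\min_Kh)$.

*Definable* means definable in a fixed polynomially bounded o-minimal structure on the real field [DM]. Semialgebraic functions are examples, as are continuous subanalytic functions restricted to a ball. A family of instances is definable if $(\varphi|_{2RB},R,h)$ depends definably on a finite-dimensional parameter.

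**Theorem A.** There is one deterministic algorithm that, after $O(m^3\log 2R)$ initial calls, finds an $\varepsilon$-optimal point within

1. $\operatorname{poly}(m)\log(1/\varepsilon)$ calls on every instance;
2. $C(\log\log 1/\varepsilon)^2$ calls on every instance of a definable family.

The constant $C$ depends only on the family, which the algorithm does not know.

For example, the functions $\varphi(z)=\lambda_{\max}(S_0+\sum z_iS_i)$, with symmetric matrices of a fixed size, form one semialgebraic family. So the theorem covers semidefinite programs without strict complementarity, with $C$ depending only on their dimensions.

**Corollary B.** Let $f:\mathbb R^n\to\mathbb R$ be convex and subanalytic, for example semialgebraic. For some $c_f>0$ and all large $N$, the algorithm finds within $N$ calls a point $x\in B$ with
$$f(x)-\min_Bf\le\exp\big(-\exp(c_f\sqrt N)\big).$$

The next result concerns the classical $\mathcal{VU}$ setting. Suppose that a convex $f:\mathbb R^n\to\mathbb R$ has a minimizer $x^*\in B$ with value $f^*$, and that for some $\mu>0$,
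$$0\in\operatorname{ri}\partial f(x^*),\qquad f(x)-f^*\ge\mu|x-x^*|^2\ \text{ near }x^*.\tag{1}$$
Put $V=\operatorname{span}\partial f(x^*)$.

The function $f$ is *partly smooth* at $x^*$ [L02] if there is a $C^2$ manifold through $x^*$, with normal space $V$ there, along which $f$ is $C^2$ and $\partial f$ is continuous at $x^*$.

It is *$C^3$-decomposable* [S] if near $x^*$ it equals $f^*+\max_{\lambda\in\Lambda}\langle\lambda,\Gamma(\cdot)\rangle$, where $\Lambda$ is compact and convex, $\Gamma$ is $C^3$, and $\Gamma(x^*)=0$. This includes finite maxima of $C^3$ functions and largest eigenvalues of $C^3$ symmetric matrix functions.

**Theorem C.** There is one deterministic first-order algorithm, knowing only $n$, that under (1) finds $x$ with $f(x)-f^*\le\varepsilon$ within

1. $o(\log 1/\varepsilon)$ calls if $f$ is partly smooth;
2. $O(\log\log 1/\varepsilon)$ calls if $f$ is partly smooth and subanalytic;
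3. $C_0n^2\log\log(1/\varepsilon)+C_f$ calls if $f$ is $C^3$-decomposable, where $C_0$ is absolute.

Part 1 includes every convex function with a unique sharp minimizer: take the manifold $\{x^*\}$. It therefore answers the question of [CD] for such functions.

**Theorem D.** For every deterministic first-order algorithm there is an analytic $f:\mathbb R\to\mathbb R$, with $1\le f''\le3$ and minimizer in $[-1,1]$, such that for every $N$ the $N$th query satisfies $f(x_N)-f^*\ge\frac18\exp(-18\cdot4^N)$.

Thus parts 2 and 3 of Theorem C have optimal order in $\varepsilon$. Theorem A is optimal up to one factor $\log\log1/\varepsilon$, which I do not remove. The constant $C$ in Theorem A is not explicit, and all results assume exact real arithmetic.

### The idea

The organizing idea comes from Gebken and Ulbrich [GU2]. They compute trust regions that provably *enclose* the minimizer, attempt a fast local method from each, and reject an attempt when its trust-region constraint is active. They prove enclosure for certain finite maxima with sharp or quadratic growth.

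We use trust regions shaped like the near-optimal sets, so that enclosure needs no growth condition. We also replace their Taylor models. Near-optimal sets of a tame problem are almost affinely self-similar at most scales. Their shape may be complicated, but the symmetry has only $O(m^2)$ parameters, and each supporting hyperplane gives an approximate *linear equation* for it. We learn the symmetry and use it to move the trust region across many scales at once.

Choosing the most optimistic consistent parameter, and counting its failures, follows the eluder-dimension argument of [RV]. A related rank argument appears in [CD]. Rescaling convex bodies to obtain symmetric limits goes back to Benzécri [Be].

## 2. Tools

We use these standard facts [DM].

- **(O1)** First-order formulas preserve definability. In a definable family of subsets of $\mathbb R$, the number of connected components is uniformly bounded.
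- **(O2)** A definable function of one variable is piecewise $C^2$ and monotone. If bounded, it has one-sided limits.
- **(O3)** A definable family of nonempty sets has a definable selection.
- **(O4)** A definable real function of $\delta>0$ is bounded by some $\delta^{-C}$ as $\delta\downarrow0$.

Let $\Diamond$ be the unit $\ell_1$-ball in $\mathbb R^m$. Fix
$$\kappa=2m^2,\qquad\beta=24m^3,\qquad A=48m^4.$$
A *frame* for a convex body $L$ is an affine bijection $F$ with $F(B)\subset L\subset F(\kappa B)$.

**Rounding.** Given a separation oracle for $L$ and an ellipsoid $E\supset L$, the shallow-cut ellipsoid method [GLS, §§3.3, 4.6] finds a frame in
$$O\big(m^2(1+\log(\operatorname{vol}E/\operatorname{vol}L))\big)$$
calls. Indeed, in coordinates where $E=B$, test the vertices of $\Diamond/(2m)$. If all lie in $L$, then $B/\kappa\subset L$. Otherwise a shallow cut reduces the volume of $E$ by a factor $e^{-\Omega(1/m)}$.

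**Lemma 1 (slabs).** Let $\phi_i,\theta_i\in\mathbb R^D$ for $1\le i\le N$, and let $0<\omega<1/D$. Suppose that $|\phi_i||\theta_j|\le Q$ for all $i,j$, that $|\langle\phi_i,\theta_i\rangle|\ge1$, and that $|\langle\phi_i,\theta_j\rangle|\le\omega$ for $i<j$. Then
$$N\le D\,\frac{\log(Q/\omega)}{\log(1/(D\omega))}.$$

*Proof.* Rescale so that $|\theta_j|\le1$ and $|\phi_i|\le Q$. Let
$$Z_i=\{\theta\in B:|\langle\phi_l,\theta\rangle|\le\omega\text{ for }l\le i\}.$$
Let $a$ be the area of $Z_{i-1}\cap\phi_i^\perp$. By symmetry and Brunn's theorem, no parallel section is larger, so $\operatorname{vol}Z_i\le2\omega a/|\phi_i|$.

The body $Z_{i-1}$ contains the bipyramid over this section with apexes $\pm\theta_i$, so $\operatorname{vol}Z_{i-1}\ge2a/(D|\phi_i|)$. Hence $\operatorname{vol}Z_N\le(D\omega)^N\operatorname{vol}B$. Since $Z_N\supset(\omega/Q)B$, the bound follows. ∎

**Lemma 2 (doubling).** A process has *progress* $\sigma$, initially $0$, and *level* $k$, initially $1$. Each step is one of the following:

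- a *success*: $\sigma$ grows by at least $k$, and $k$ doubles;
- a *failure*: $\sigma$ grows by at least $c_0\in(0,1]$, and $k$ becomes $\max(1,k/2)$.

Consider the steps that start with $\sigma<S$, where $S\ge2$.

(a) Their levels are at most $2S$ and sum to $O(S/c_0)$.

(b) Suppose that, for each $k$, the values of $\sigma$ at which level $k$ can fail are covered by $C$ intervals of length $Ck$. Then there are $O_{C,c_0}(\log S)$ such steps.

*Proof.* Reaching level $k\ge2$ requires a success at level $k/2$, so $k\le2S$. Such a success also occurs between any two failures at level $k$.

Leaving out the last step, the levels of successes therefore sum to at most $S$, and the levels of failures with $k\ge2$ sum to at most $2S$. There are at most $S/c_0$ failures at level $1$. This proves (a).

Failures at level $k$ occur at values of $\sigma$ at least $c_0k/2$ apart. Under (b), there are thus $O(1)$ failures at each of $O(\log S)$ levels. Successes outnumber failures by at most $\log_2(4S)$. ∎

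## 3. A uniformly fast line search

The procedure below combines Schröder's correction for multiple roots with the schedule of Abbott's quadratic interval refinement, as [SM] does for polynomials.

**Lemma 3.** Let $\psi:\mathbb R\to\mathbb R$ be convex with $\psi(0)\le0<\psi(1)$, and let $0<\nu\le1/20$. In $O(\log1/\nu)$ calls one can find $0\le l<x\le1$ with $\psi(l)\le0<\psi(x)$ and $x-l\le\nu$.

If $\psi|_{[0,4]}$ ranges over a definable family, the same procedure uses $O(\log\log1/\nu)$ calls, uniformly over the family.

*Proof.* Maintain a bracket $[l,x]$ of width $\Delta$, starting from $[0,1]$, and a level $k$ as in Lemma 2. Query $x_i=x+i\Delta$ for $i=1,2$, obtaining subgradients $g_i>0$. Put
$$n_i=\psi(x_i)/g_i,\qquad\hat r=x_1-\frac{\Delta n_1}{n_2-n_1}.$$
Test whether $[l,x]\cap[\hat r-\Delta e^{-k}/2,\ \hat r+\Delta e^{-k}/2]$ is a bracket. If it is, adopt it and declare success. Otherwise, or if $n_1=n_2$, bisect and declare failure. Lemma 2(a), with $\sigma=\log(1/\Delta)$, gives the first bound.

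For the second bound, let $r$ be the largest zero of $\psi$. For $0<d\le3$ put
$$w(d)=\frac{\psi(r+d)}{d\,\psi'_+(r+d)}\in(0,1].$$
We consider three exceptional sets of values of $d$. By (O1), each has a uniformly bounded number of components.

(i) The set where $\psi$ is not $C^2$ near $r+d$ is finite.

(ii) For some $w_0\in(0,1)$ depending only on the family, $\{w<w_0\}$ contains no interval $[d,2d]$. Otherwise (O3) selects, for each $\zeta\in(0,1)$, a member and a $d$ with $w<\zeta$ on $[d,2d]$. Integration gives $\psi(r+2d)/\psi(r+d)\ge2^{1/\zeta}$, contradicting (O4).

(iii) Consider the points outside (i) where $|d\,w'(d)|>\xi$. On any interval $[a,b]$ of such points $w$ is monotone, so $\xi\log(b/a)\le1$. The supremum of $b/a$ over the family is therefore finite. It is definable and monotone in $\xi$, so by (O4) it is at most $\xi^{-C}$ for all $\xi\le1/2$.

Take $\xi=w_0e^{-k}/25$, and suppose $[\Delta,3\Delta]$ avoids all three sets. Put $d_i=x_i-r$ and $w_i=w(d_i)$ for $i=1,2$. Then $\Delta<d_1\le2\Delta$, $d_2=d_1+\Delta$, $n_i=w_id_i$ and $|w_2-w_1|\le\xi$. Hence
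$$|\hat r-r|=\left|\frac{d_1d_2(w_2-w_1)}{w_1\Delta+(w_2-w_1)d_2}\right|\le\frac{12\Delta\xi}{w_0}<\frac{\Delta e^{-k}}2,$$
and the step succeeds. So the values of $\sigma$ at which level $k$ can fail are covered by $O(1)$ intervals of length $O(k)$. Apply Lemma 2(b). ∎

## 4. Caps are almost self-similar at most scales

Let $L$ be a convex body and $h$ a nonconstant affine function. For $0<t\le\max_Lh-\min_Lh$, the *cap of height $t$* is
$$L_t=L\cap\{h\le\min_Lh+t\}.$$
A frame $F$ for $L_t$ gives a *normalization* $(G,c)$, where $G=F^{-1}L_t$ and $c$ is the unit vector along $\nabla(h\circ F)$.

All normalizations lie in the space $\mathcal N$ of pairs $(G,c)$ with $G$ a convex body, $B\subset G\subset\kappa B$ and $|c|=1$. This space is compact in the Hausdorff topology. For such a pair put
$$d_*=-\min_G\langle c,\cdot\rangle\in[1,\kappa].$$
Let $\ell$ be the positive multiple of $\langle c,\cdot\rangle+d_*$ with $\ell(G)=[0,1]$. For fixed $s>0$, the set $G\cap\{\ell\le s\}$ depends continuously on the pair, since the half-space meets the interior of $G$.

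For an affine vector field $X(z)=Mz+b$, let $\Psi_\tau$ be the flow of $\dot z=-X(z)$. In homogeneous coordinates,
$$\Psi_\tau=e^{-\tau\hat X},\qquad\hat X=\begin{pmatrix}M&b\\0&0\end{pmatrix}.$$
Call $X$ *admissible* if all entries of $M$ and $b$ lie in $[-\beta,\beta]$, $M^\top c=c$, and $d(X):=\langle c,b\rangle\ge0$. Then $(M,b)$ has Frobenius norm at most $A$, and
$$\langle c,\Psi_\tau z\rangle=e^{-\tau}\langle c,z\rangle-(1-e^{-\tau})\,d(X).\tag{2}$$

A *$\delta$-contact* is a pair $(z,a)$ with
$$|a|=1,\quad\operatorname{dist}(z,G)\le\delta^3,\quad\langle c,z\rangle\le\tfrac12,\quad\langle a,y-z\rangle\le0\ \text{ for all }y\in G.$$
A *$\delta$-symmetry* is an admissible $X$ with $d(X)=d_*$ and $|\langle a,X(z)\rangle|\le\delta$ at every $\delta$-contact. A height $t$ is *$\delta$-bad* if some normalization of the cap of height $t$ has no $\delta$-symmetry.

**Proposition 4.** Fix a definable family of instances and a sequence $\delta_k\to0$ in $(0,e^{-A}]$. There is $C$ such that, for every instance and every $k$, the $\delta_k$-bad heights form at most $C$ intervals, each with endpoint ratio at most $\delta_k^{-C}$.

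*Proof.* Call $(G,c)\in\mathcal N$ *self-similar* if there is a field $X$, with $\hat X$ diagonalizable over $\mathbb R$, such that
$$\Psi_\tau G=G\cap\{\ell\le e^{-\tau}\},\qquad\ell\circ\Psi_\tau=e^{-\tau}\ell\qquad(\tau\ge0).\tag{3}$$
Fix $0<\delta\le e^{-A}$. Let $\mathcal Z\subset\mathcal N$ be the closure of the set of pairs with no $\delta$-symmetry.

**Step 1: no self-similar pair lies in $\mathcal Z$.**

Differentiating (3) gives $M^\top c=c$ and $d(X)=d_*$. For $0<s\le1$, the map $s^{\hat X}$ sends $B$ into $\kappa B$. Its entries are thus bounded by $\kappa$, and the eigenvalues of $\hat X$ are nonnegative. The set $G\cap\{\ell\le s\}$ contains a translate of $sG$, so comparing volumes gives $\operatorname{tr}M\le m$.

Newman's inequality [N] states that $p(s)=\sum a_js^{w_j}$, with distinct $w_j\ge0$, satisfies
$$\sup_{(0,1]}|sp'(s)|\le11\Big(\sum w_j\Big)\sup_{(0,1]}|p|.$$
Apply it to the entries of $s^{\hat X}$ at $s=1$. The entries of $M$ and $b$ are then at most $11m\kappa<\beta$ in absolute value.

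Let $(z,a)$ be a $\delta$-contact, and let $y\in G$ be nearest to $z$. Then $\langle c,y\rangle\le3/4$, so $\ell(y)\le1-1/(8\kappa)$. By (3), $\Psi_\tau y\in G$ for $|\tau|\le1/(8\kappa)$. This trajectory has acceleration at most $A^3$, so
$$\delta^3\ge\langle a,\Psi_\tau y-y\rangle\ge-\tau\langle a,X(y)\rangle-A^3\tau^2/2.$$
Taking $\tau=\pm\delta^{3/2}$ and using $|X(z)-X(y)|\le A\delta^3$ gives
$$|\langle a,X(z)\rangle|\le A^3\delta^{3/2}\le\delta/2.$$

Now let $(G_j,c_j)\to(G,c)$, and set
$$X_j(z)=X(z)+c_j\big(\langle c_j,z-X(z)\rangle+d_{*,j}\big).$$
Then $X_j\to X$. For large $j$, the field $X_j$ is admissible for $(G_j,c_j)$, with $d(X_j)=d_{*,j}$. The $\delta$-contacts of these pairs are bounded, and their limits are $\delta$-contacts of $(G,c)$. So $X_j$ is a $\delta$-symmetry for all large $j$.

**Step 2: if $L$ is definable, every limit of normalizations of $L_t$ as $t\to0$ is self-similar.**

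Choose frames $F_t$ definably by (O3). By (O2), applied to support functions, the normalizations converge to a pair $(G,c)$. For $0<s\le1$, the maps $F_t^{-1}F_{st}$ send $B$ into $\kappa B$. Hence
$$\Phi_s=\lim_{t\to0}F_t^{-1}F_{st}$$
exists and is definable in $s$. Passing to the limit gives
$$\Phi_s\Phi_{s'}=\Phi_{ss'},\qquad\Phi_sG=G\cap\{\ell\le s\},\qquad\ell\circ\Phi_s=s\ell.$$

Each $\Phi_s$ is invertible, since its image has interior. So $\Phi$ extends to a homomorphism from $(0,\infty)$ to the affine group. It is continuous somewhere by (O2), hence everywhere. Thus $\Phi_s=s^{\hat X}$ for some affine field $X$.

Put $\hat X$ in real Jordan form. A nonreal eigenvalue would give a definable function with infinitely many isolated zeros, contradicting (O1). A nontrivial Jordan block would make $\log$, and hence $\exp$, definable, contradicting (O4). So $(G,c)$ is self-similar.

Any other frames differ from $F_t$ by affine maps that are bounded together with their inverses. Their limits are therefore affine images of $(G,c)$, and are self-similar too.

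**Step 3: uniformity.**

Let $R(\delta)$ be the supremum of $t'/t$ over all instances and all intervals $[t,t']$ of $\delta$-bad heights. Set $R(\delta)=1$ if there are none.

Suppose $R(\delta)=\infty$. For each $\rho\in(0,1)$, select definably an instance, a height $t$ such that all of $[\rho t,t]$ is $\delta$-bad, and a normalization of $K_t$. As $\rho\to0$, these normalizations converge to a definable pair $(L,c)$.

Fix $s\in(0,1)$. For $\rho<s$, the height $st$ is bad. Taking a subsequential limit of the offending frames shows that $L\cap\{\ell\le s\}$ has a normalization in $\mathcal Z$. Now let $s\to0$. By compactness and Step 2, $\mathcal Z$ contains a self-similar pair, contradicting Step 1.

So $R(\delta)$ is finite for every $\delta\le e^{-A}$. Badness is a first-order condition on the instance, $\delta$ and $t$, so $R(\cdot)$ is definable. By (O4), $R(\delta_k)\le\delta_k^{-C}$ for large $k$, and for all $k$ after increasing $C$. The number of intervals is bounded by (O1). ∎

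## 5. Proof of Theorem A

### The algorithm

The algorithm maintains a cap $K\cap\{h\le H\}$ and a frame $F$ for it. It knows $H$, but not the height $t$ of the cap. The ellipsoid $F(\kappa B)$ encloses all minimizers, and $F(0)$ is feasible with error at most $t$.

Start by rounding $K$, and set $k=1$. Each step works in the current normalization $(G,c)$, with
$$T=k+2A,\quad s=e^{-T},\quad\delta=e^{-4AT},\quad J=A^3T^2,\quad\eta=T/J,\quad\Delta=e^{2A}.$$
Each step begins with an empty list of contacts and proceeds as follows.

1. **Choose a field.** Maximize
$$(e^T-1)\,d(X)-T\operatorname{tr}M$$
over admissible $X$ satisfying $|\langle a,X(z)\rangle|\le\delta$ at all listed contacts. This is a linear program. If it is infeasible, the step fails.

2. **Test its flow.** For $0\le j\le J$ put $\rho_j=\frac12-\frac j{4J}$ and $P_j=\Psi_{j\eta}(\rho_j\Diamond)$. If $P_J\not\subset G$, find a contact by Lemma 5 below, add it to the list, and return to item 1.

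3. **Test enclosure.** Put $\Psi=\Psi_T$ and
$$G'=G\cap\{\langle c,\cdot\rangle\le s-(1-s)d(X)\}.$$
By (2), $\Psi^{-1}G'\supset\Diamond/4$. Round $\Psi^{-1}G'\cap\Delta B$, starting from the trust region $\Delta B$, and obtain a frame $F'$. The step succeeds if
$$|F'(0)|+\kappa\|DF'\|<\Delta,$$
and fails otherwise.

After a success, the new cap is $F(G')$, its frame is $F\Psi F'$, and $k$ doubles. After a failure, the new cap is $F(G\cap\{\langle c,\cdot\rangle\le0\})$. Round it starting from $F(\kappa B)$, and replace $k$ by $\max(1,k/2)$. All roundings within a step cost $\operatorname{poly}(m)$ calls.

**Progress.** In a success, $\Psi^{-1}G'\cap\Delta B$ lies in the interior of $\Delta B$, so the trust-region constraint is inactive. By convexity, $\Psi^{-1}G'\subset\Delta B$, and the new frame is valid.

By (2), $G'$ then has width at most $2\Delta s=2e^{-k}$ in direction $c$, while $G$ has width at least $2$. So a success multiplies $t$ by at most $e^{-k}$. A failure multiplies it by at most $\kappa/(\kappa+1)$. Lemma 2 therefore applies with $\sigma=\log(t_0/t)$, where $t_0=\max_Kh-\min_Kh$.

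### A wrong field is refuted cheaply

**Lemma 5.** If $P_J\not\subset G$, then $O(m\log J)$ calls and one line search with $\nu=\delta^3$ produce a $\delta$-contact $(z,a)$ with $|\langle a,X(z)\rangle|\ge e^{-2AT}$.

*Proof.* By (2), every $P_j$ lies in $\{\langle c,\cdot\rangle\le1/2\}$. In this half-space, membership in $G$ is equivalent to $\varphi\circ F\le0$. Testing $P_j\subset G$ takes $2m$ calls, and $P_0\subset G$. Bisection finds $j$ with $P_j\subset G$ and $P_{j+1}\not\subset G$. So for some vertex $v$ of $\Diamond$,
$$p=\Psi_{j\eta}(\rho_jv)\in G,\qquad p'=\Psi_{(j+1)\eta}(\rho_{j+1}v)\notin G.$$

Pull this segment back by $\Psi_{j\eta}$, whose linear part is $E=e^{-j\eta M}$. Its endpoints become $w_0=\rho_jv$ and $w_1=\Psi_\eta y$, where $y=\rho_{j+1}v=w_0-\eta v/(4T)$.

On $B$ we have $|X|\le2A$. Hence $|w_1-y|\le2A\eta$ and $|w_1-y+\eta X(y)|\le A^2\eta^2$. It follows that, for every $w\in[w_0,w_1]$,
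$$|w-w_0|\le3A\eta,\qquad\Big|\frac{w_1-w_0}\eta+\frac v{4T}+X(w)\Big|\le3A^2\eta=\frac3{AT}.\tag{4}$$

Since $P_j\subset\kappa B$, we have $\|E\|\le4\kappa\sqrt m$, and so $|p'-p|\le1/4$. Apply Lemma 3 to $x\mapsto\varphi(F(p+x(p'-p)))$. For $x\in[0,4]$, the argument of $\varphi$ lies in
$$F(G+B)\subset K+\tfrac12(K-K)\subset2RB.$$
These restrictions therefore lie in a definable family whenever the instances do.

The search returns $z\in[p,p']$ with $\varphi(Fz)>0$ and $\operatorname{dist}(z,G)\le\delta^3$. Normalize the subgradient of $\varphi\circ F$ at $z$ to a unit vector $a$. It strictly separates $z$ from $G$, so $(z,a)$ is a $\delta$-contact.

Put $w=\Psi_{j\eta}^{-1}z$ and $\hat a=E^\top a/|E^\top a|$. Separation from $p$ gives $\langle\hat a,w_1-w_0\rangle>0$. Separation from $P_j$ gives $\langle\hat a,w\rangle\ge\rho_j/\sqrt m$. By the first part of (4),
$$\langle\hat a,v\rangle\ge\frac1{\sqrt m}-12A\eta\ge\frac1{2\sqrt m}.$$
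By the second part,
$$\langle\hat a,X(w)\rangle\le-\frac1{8T\sqrt m}+\frac3{AT}\le-\frac1{AT}.$$
Finally, $X(z)=EX(w)$ and $|E^\top a|\ge e^{-AT}$. So $|\langle a,X(z)\rangle|\ge e^{-AT}/(AT)\ge e^{-2AT}$. ∎

Apply Lemma 1 to the successive fields of one step and the functionals $X\mapsto e^{2AT}\langle a,X(z)\rangle$. The parameters are $D=m(m+1)$, $Q=e^{3AT}$ and $\omega=e^{-2AT}$. It follows that **each step lists at most $5D$ contacts**.

By Lemmas 3 and 5, a step at level $k$ therefore costs $\operatorname{poly}(m)\,k$ calls on any instance. On a definable family it costs $O(\log2k)$ calls.

### A symmetry forces success

**Lemma 6.** If $(G,c)$ has a $\delta$-symmetry $X^*(z)=M^*z+b^*$, then the step succeeds.

*Proof.* The field $X^*$ is always feasible in item 1, so item 3 is reached with some field $X$. Let $v(y)$ be the volume of $G_y=G\cap\{\langle c,\cdot\rangle\le y-d_*\}$.

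For $0<y\le1$, the cap $G_y$ contains a ball of radius $y/(2\kappa)$. Its surface area is thus at most $2m\kappa\,v(y)/y$. The flux of $X^*$ through its top face is $yv'(y)$. Every other boundary point, together with an outer unit normal, is a $\delta$-contact. The divergence theorem gives
$$\left|\frac{v'(y)}{v(y)}-\frac{\operatorname{tr}M^*}y\right|\le\frac{2m\kappa\delta}{y^2}.$$
Integrate over $[s,1]$. Since $2m\kappa\delta/s\le\log2$, we get
$$v(s)\le2e^{-T\operatorname{tr}M^*}(2\kappa)^m.$$

The cap $G'$ is $G_{qs}$, where
$$q=1+d_*+(e^T-1)(d_*-d(X))>0.$$
Optimality of $X$ in item 1, compared with $X^*$, says that
$$T(\operatorname{tr}M-\operatorname{tr}M^*)\le1+d_*-q.$$
Convexity gives $v(qs)\le\max(1,q)^mv(s)\le m!\,e^qv(s)$. Combining these bounds,
$$\operatorname{vol}(\Psi^{-1}G')=e^{T\operatorname{tr}M}v(qs)\le2\,m!\,e^{1+\kappa}(2\kappa)^m.$$

If $y\in\Psi^{-1}G'$, the convex hull of $y$ and $\Diamond/4$ has volume at least $2^{1-m}\|y\|_\infty/m!$. Hence
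$$|y|\le\sqrt m\,(m!)^2e^{1+\kappa}(4\kappa)^m\le e^A.$$
So $F'(B)\subset e^AB$, and $|F'(0)|+\kappa\|DF'\|\le(1+\kappa)e^A<\Delta$. ∎

### Conclusion

Let $S=\log(1/\varepsilon)$. Once $\sigma\ge S$, the point $F(0)$ is $\varepsilon$-optimal. Lemma 2(a) and the cost per step give part 1 of Theorem A.

For part 2, Lemma 6 shows that level $k$ can fail only at a $\delta_k$-bad height, where $\delta_k=e^{-4A(k+2A)}$. By Proposition 4, the corresponding values of $\sigma$ are covered by $O(1)$ intervals of length $O(k)$. By Lemma 2, there are $O(\log S)$ steps, each costing $O(\log S)$ calls. ∎

**Proof of Corollary B.** Evaluate $f$ at $0$ and at the vertices of the unit $\ell_1$-ball. Let $L$ be the largest vertex value minus $f(0)$. Every coordinate of a subgradient at $0$ is at most $L$ in absolute value. In particular, $0$ is optimal if $L=0$.

Otherwise put $\tilde f=(f-f(0))/L$, and minimize $y$ over
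$$\{(x,y):\max(|x|-1,\ \tilde f(x)-y,\ y-3)\le0\}.$$
This body lies between the balls of radii $1/\sqrt n$ and $3+\sqrt n$ about $(0,2)$. Translate, rescale and apply Theorem A. ∎

## 6. Proof of Theorem C

Under the hypotheses of Theorem C the symmetry is an Euler identity for $f$ itself, and no line search is needed. Let $U=V^\perp$ and $W^*=\frac12P_U+P_V$, where $P_U,P_V$ are the orthogonal projections.

Call a nondecreasing function $\omega$ a *valid tolerance* if, for all $y$ near $x^*$ and all $g\in\partial f(y)$,
$$|\langle g,W^*(y-x^*)\rangle-\gamma|\le\omega(\gamma)\gamma,\qquad\text{where }\gamma=f(y)-f^*.\tag{5}$$

**Lemma 7.** In case 1 of Theorem C, every positive constant is a valid tolerance. In case 2, $\gamma^{1/j}$ is valid for some integer $j\ge1$. In case 3, $\gamma^{1/3}$ is valid.

*Proof.* Take $x^*=0$ and $f^*=0$, and write points as $u+v\in U\oplus V$.

*Case 1.* The manifold is locally $\{u+\chi(u)\}$, where $\chi:U\to V$ is $C^2$ with $\chi(0)=0$ and $D\chi(0)=0$. Let $\chi_2$ and $q$ be the quadratic Taylor terms of $\chi$ and of $u\mapsto f(u+\chi(u))$. By (1), $q$ is positive definite.

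Let $\varsigma_x$ be the support function of $\partial f(x)$. Fix $u$ and $v$, and write
$$\sqrt t\,u+tv=p_t+tw_t,\qquad p_t=\sqrt t\,u+\chi(\sqrt t\,u).$$
Then $w_t\to v-\chi_2(u)$ as $t\downarrow0$. Convexity gives
$$\varsigma_{p_t}(w_t)\le\frac{f(p_t+tw_t)-f(p_t)}t\le\varsigma_{p_t+tw_t}(w_t).$$
Use continuity of $\partial f$ along the manifold on the left, and upper semicontinuity on the right. This yields
$$f_t(u+v):=\frac{f(\sqrt t\,u+tv)}t\longrightarrow f_0(u+v):=q(u)+\varsigma_0(v-\chi_2(u)).$$
The functions are convex, so the convergence is locally uniform. By (1), $f_0>0$ away from $0$.

We have $f_0(s^{W^*}z)=sf_0(z)$. For $\xi\in\partial f_0(z)$, the smooth function $s\mapsto sf_0(z)-\langle\xi,s^{W^*}z\rangle$ is therefore minimal at $s=1$. Hence $\langle\xi,W^*z\rangle=f_0(z)$.

Now let $0\ne y_i=u_i+v_i\to0$ and $g_i\in\partial f(y_i)$. Put
$$t_i=|u_i|^2+|v_i|,\qquad z_i=t_i^{-W^*}y_i,\qquad\xi_i=t_i^{W^*}g_i/t_i\in\partial f_{t_i}(z_i).$$
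Every subsequence has a further subsequence along which $z_i\to z\ne0$ and $\xi_i\to\xi\in\partial f_0(z)$. So
$$\frac{\langle g_i,W^*y_i\rangle}{f(y_i)}=\frac{\langle\xi_i,W^*z_i\rangle}{f_{t_i}(z_i)}\longrightarrow1.$$

*Case 2.* For small $\gamma$, consider the supremum of $|\langle g,W^*y\rangle/f(y)-1|$ over $0<f(y)\le\gamma$ and $g\in\partial f(y)$. It is definable, and it tends to $0$ by case 1. By the Łojasiewicz inequality it is at most a positive power of $\gamma$ for small $\gamma$.

*Case 3.* Put $\psi_\lambda=\langle\lambda,\Gamma\rangle$. By the chain rule, each $g\in\partial f(y)$ equals $\nabla\psi_\lambda(y)$ for some $\lambda\in\Lambda$ with $\psi_\lambda(y)=f(y)$. Also $\nabla\psi_\lambda(0)\in\partial f(0)\subset V$.

Expand $\langle\nabla\psi_\lambda(y),W^*y\rangle-\psi_\lambda(y)$ at $0$. The linear term and the term quadratic in $u$ cancel. With $t=|u|^2+|v|$, what remains is
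$$O(|u||v|+|v|^2+|y|^3)=O(t^{3/2}),$$
uniformly in $\lambda$. By (1), $f(y)$ is at least a positive multiple of each of $|v|$ and $|u|^2$. So the error is $O(f(y)^{3/2})$. ∎

### The local routine

The input is a center $x_0$, a radius $\Delta$ and a tolerance $\omega$. The unknowns are a symmetric matrix $W$, a vector $b$ and a number $\zeta$, with
$$\tfrac12I\preceq W\preceq I,\qquad|b|\le\Delta,\qquad f(x_0)-\sqrt\Delta\le\zeta\le f(x_0).$$
Iteration $i$ does the following.

1. Minimize $\zeta$ subject to all current constraints, obtaining $(W_i,b_i,\zeta_i)$. Stop if they are infeasible.
2. Query $y_i=x_0+W_i^{-1}b_i$, obtaining $f(y_i)$ and $g_i$. Put $\gamma_i=f(y_i)-\zeta_i$, and stop if $\gamma_i\le0$.
3. Add the constraint $|r_i(W,b,\zeta)|\le\omega(\gamma_i)\gamma_i$, where
$$r_i(W,b,\zeta)=\langle g_i,W(y_i-x_0)-b\rangle-f(y_i)+\zeta.$$

Suppose $\omega$ is valid, $\Delta$ is small enough, and the trust region encloses the minimizer: $|x^*-x_0|\le\Delta$. All queries lie within $3\Delta$ of $x^*$.

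The triple $(W^*,W^*(x^*-x_0),f^*)$ is then feasible initially, and it stays feasible. Indeed, while it is feasible we have $\zeta_i\le f^*$. Hence $0\le f(y_i)-f^*\le\gamma_i$, and (5) implies the new constraint. In particular, the routine stops only at an exact minimizer. Also $\gamma_i=O(\sqrt\Delta)$.

Regard $r_i/\gamma_i$ as a linear functional of $(W,b,\zeta-f(x_0),1)\in\mathbb R^D$, where $D\le4n^2$. Its norm is $O(1/\gamma_i)$. It equals $-1$ at the $i$th candidate, and is at most $\omega(\gamma_i)$ in absolute value at all later candidates. So Lemma 1 applies to any subsequence of the iterations. We use it in two ways.

**(I)** Let $\omega\equiv e^{-j^3}$ with $j^3\ge2\log D$. The number of $i$ with $\gamma_i\ge\varepsilon$ is at most
$$2D\big(1+j^{-3}\log(C_f/\varepsilon)\big).$$

**(II)** Let $\omega(\gamma)=\gamma^{1/j}$. For small $t$, take $Q=t^{-3}$ and tolerance $t^{1/j}$ in Lemma 1. At most $8Dj$ indices then have $\gamma_i\in[t^2,t]$. Covering the range by repeated squaring, the number of $i$ with $\gamma_i\ge\varepsilon$ is at most
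$$8Dj\big(1+\log_2\log(1/\varepsilon)\big).$$

### Globalization

Run stages $N=1,2,4,\dots$. In stage $N$, first take $N$ steps of the ellipsoid method on $B$, and let $x_0$ be its best point. Then, for each integer $1\le j\le\sqrt N$, run the local routine from $x_0$ with $\Delta=1/N$, once with $\omega\equiv e^{-j^3}$ and once with $\omega(\gamma)=\gamma^{1/j}$. Allow each run $\lfloor N/j^2\rfloor$ calls. Always report the best point seen.

The stages up to $N$ cost at most $10N$ calls. The ellipsoid method converges linearly, so (1) gives $|x_0-x^*|\le1/N$ for all large $N$. For each fixed valid tolerance, the analysis above thus applies in all late stages.

In case 1, bound (I) shows that accuracy $\varepsilon$ is reached in any stage with
$$N\ge(2D/j)\log(1/\varepsilon)+C_{f,j}.$$
Since $j$ can be arbitrarily large, the total cost is $o(\log1/\varepsilon)$.

In cases 2 and 3, bound (II) gives a total of $O(n^2j^3\log\log1/\varepsilon)+C_f$ calls, with an absolute implied constant. In case 3 we may take $j=3$. ∎

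## 7. Proof of Theorem D

We use a resisting oracle in the spirit of [BWW]. Put $\rho_i=\exp(-9\cdot4^i)$, and start with $f_0(x)=x^2$ and its minimizer $a_0=0$. We maintain $1\le f_N''\le3$ on $\mathbb R$.

Suppose the algorithm queries $x_N$. If $|x_N-a_{N-1}|\ge\rho_N$, keep $f_N=f_{N-1}$ and $a_N=a_{N-1}$. Otherwise put $a_N=a_{N-1}+2\rho_N$ and $f_N=f_{N-1}+c_NP_N$, where
$$P_N(x)=\tanh(x-a_N)\prod_{i<N}\tanh^2(x-x_i),\qquad c_N=-\frac{f_{N-1}'(a_N)}{P_N'(a_N)}.$$
Answer the query using $f_N$.

Earlier answers are unchanged, and $f_N'(a_N)=0$. For $i\le N$,
$$|a_N-x_i|\ge\rho_i-2\sum_{j>i}\rho_j\ge\rho_i/2.$$
Hence
$$|c_N|\le6\rho_N\prod_{i<N}(4/\rho_i)^2\le16^N\exp(-3\cdot4^N),$$
and $\sum|c_N|<1/4$.

On the strip $|\operatorname{Im}x|\le\pi/4$ we have $|P_N|\le1$. Cauchy's estimate gives $|P_N''|\le4$ on $\mathbb R$, so the bounds on $f_N''$ persist. The limit $f$ is analytic, satisfies $1\le f''\le3$, and agrees with every answer. Its minimizer $\lim a_N$ lies in $[-1,1]$, at distance at least $\rho_N/2$ from $x_N$. Therefore $f(x_N)-f^*\ge\rho_N^2/8$. ∎
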